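\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\E{\mathbf E}
\newcommand\X{\mathcal X}
\newcommand\fr{\mathfrak}
\newcommand\dd{\mathrm d}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\exc{exc}
\DeclareMathOperator\Hol{Hol}
\renewcommand\le\leqslant
\renewcommand\ge\geqslant

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
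\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}.\Alph{subsection}}

\title{On the quasiisometric rigidity of Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simply connected nilpotent Lie group which is quasiisometric to a Carnot group is isomorphic to it. This confirms the conjectural quasiisometry classification of nilpotent groups whenever one of the two groups is Carnot, in every dimension and every nilpotency class. More generally, we show that any two quasiisometric simply connected nilpotent Lie groups have the same Carnot quotients. A consequence is that a finitely generated group quasiisometric to a Carnot group is virtually a lattice in it.
\end{abstract}
\maketitle

\section{Introduction}

By Gromov's theorem on polynomial growth \cite{Gro}, virtual nilpotency is a quasiisometry invariant of finitely generated groups. How much of the algebraic structure of a nilpotent group is retained by its large-scale geometry is an old problem. The expected answer is the following.

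\begin{conjecture}[{see \cite[Conjecture 19.114]{CorQI}}]\label{conj}
Quasiisometric simply connected nilpotent Lie groups are isomorphic.
\end{conjecture}

Let $G$ be such a group. Its \emph{associated Carnot graded group} $\gr(G)$ has Lie algebra $\bigoplus_i C^i\fr g/C^{i+1}\fr g$, and $G$ is \emph{Carnot} if $G\cong\gr(G)$. Pansu proved that the isomorphism type of $\gr(G)$ is a quasiisometry invariant \cite{Pan83,Pan89}. This settles Conjecture~\ref{conj} when \emph{both} groups are Carnot. The first question it leaves open is whether a group that is not Carnot can be quasiisometric to its own asymptotic cone $\gr(G)$.

This question has been approached by computing invariants. Shalom gave the first examples where $G$ and $\gr(G)$ are not quasiisometric, using Betti numbers \cite{Sha}, and his method was extended to the real cohomology algebra \cite{Sau,GK,AY}. Llosa Isenrich, Pallier and Tessera found that Dehn functions can also separate $G$ from $\gr(G)$ \cite{LPT}. Garc\'ia-Mej\'ia, Llosa Isenrich and Pallier carried this out for an uncountable family of central products \cite[Corollary D]{GLP}. In this work we answer the question for all groups.

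\begin{theoremintro}[Carnot groups are rigid]\label{th:A}
Let $G$ be a simply connected nilpotent Lie group which is quasiisometric to a Carnot group $N$. Then $G\cong N$. In particular, $G$ is quasiisometric to $\gr(G)$ if and only if $G$ is Carnot.
\end{theoremintro}

Theorem~\ref{th:A} follows from a statement in which neither group needs to be Carnot, and which provides a quasiisometry invariant of all nilpotent groups.

\begin{theoremintro}[Carnot quotients]\label{th:B}
Let $G$ and $H$ be quasiisometric simply connected nilpotent Lie groups and let $Q$ be a Carnot group. If $Q$ is a quotient of $H$, then it is a quotient of $G$.
\end{theoremintro}

For instance, if $H/C^kH$ is Carnot for some $k$, then $G/C^kG\cong H/C^kH$. For discrete groups we obtain the following.

\begin{corollaryintro}\label{cor:C}
A finitely generated group which is quasiisometric to a Carnot group $N$ has a finite index subgroup isomorphic to a lattice in $N$. Among finitely generated nilpotent groups, having systolic growth equivalent to word growth is a quasiisometry invariant.
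\end{corollaryintro}

\begin{example}
Let $K$ and $L$ be simply connected nilpotent Lie groups with one-dimensional centres and of classes $k>\ell\ge2$. The centre of $K\times_ZL$ is a line, whereas that of $\gr(K\times_ZL)=\gr(K)\times\gr(L/Z(L))$ is not. Hence the conclusion of \cite[Corollary D]{GLP} holds with no further assumption on $K$ and $L$. Theorem~\ref{th:A} also applies to $L_{5,5}\times_ZL_{5,5}$, which has the same Dehn function and the same Betti numbers as its associated Carnot graded group \cite[Table 2]{GLP}.
\end{example}

Theorem~\ref{th:A} fails for slightly weaker equivalence relations. The groups $G$ and $\gr(G)$ are always $O(r^e)$-bilipschitz equivalent for some $e<1$ \cite{CorSBE}, and $L^p$ orbit equivalent for some $p>1$ \cite[Theorem 1.4]{DLT}.\footnote{The preprint \cite{Das} announces Conjecture~\ref{conj} for groups with lattices, as a consequence of the assertion that integrably measure equivalent nilpotent groups have isomorphic Malcev completions. That assertion is incompatible with \cite[Theorem 1.4]{DLT}, and we make no use of it.}

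We prove Theorem~\ref{th:B} by constructing a homomorphism out of the quasiisometry. As in \cite{Sha,Can,AY}, the translates of a quasiisometry form a compact dynamical system carrying a cocycle. The average of its Maurer--Cartan form is a linear map of Lie algebras, which in general does not respect brackets. Vanishing of reduced cohomology, the tool behind Shalom's theorem, removes only the quadratic part of the error. Our main task is to show that after a bounded perturbation the cocycle is already a homomorphism modulo a normal subgroup of class at most three, which is close enough to having class two for this tool to suffice.

We do not prove Conjecture~\ref{conj} in full. The grading of $Q$ is used in an essential way in Lemma~\ref{lem:bracket}, and the simplest case that our method leaves open is the following.

\begin{ques}
Does Conjecture~\ref{conj} hold for all groups of nilpotency class three?
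\end{ques}

\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we set up the dynamical system and the rescaled maps. In \S\ref{sec:tame} we find many directions along which the rescaled maps converge at a polynomial rate. In \S\ref{sec:reduction} we use this rate to reduce the cocycle. The results stated above are deduced in \S\ref{sec:proofs}. Only the first proposition of each of \S\ref{sec:tame} and \S\ref{sec:reduction} is used later.

\subsection*{Notations and conventions}
Nilpotent Lie groups are simply connected and are identified with their Lie algebras, written in gothic letters, by the exponential map. In a Carnot group $N$ with $\fr n=\bigoplus_{i\le s}\fr n_i$ we write $p_i$ for the components of $p$, $\delta_r$ for the dilations, $\dist$ for a Carnot--Carath\'eodory distance, $|p|=\dist(1,p)$ and $B_r=B(1,r)$. Euclidean and Hilbert--Schmidt norms are written $\|\cdot\|$. Then $|p|$ is comparable to $\max_i\|p_i\|^{1/i}$. The constants $C<\infty$ and $c>0$ may change from line to line.

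We use Pansu's differentiability theorem \cite{Pan89} freely. We also use that if $Y_1,\dots,Y_n$ generate a nilpotent Lie algebra, then every element of norm at most $T\ge1$ is a product of boundedly many $e^{tY_j}$ with $|t|\le CT$. This is seen by lifting to a free nilpotent group and dilating.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $f\colon G\to H$ is a quasiisometry of nilpotent Lie groups of class at most $s$.

\subsection{The space of translates}
We may assume that $f$ is smooth and that all left-invariant derivatives of $f^{-1}\dd f$ are bounded. Indeed, we can interpolate the values of $f$ on a net using a partition of unity $(t_i)$ and the equivariant barycentre $b$ defined by $\sum t_i\log(b^{-1}h_i)=0$.

The maps $g\mapsto f(g_0)^{-1}f(g_0g)$, for $g_0\in G$, then have compact closure in $C^\infty(G,H)$, and $G$ acts on this closure on the right. Fix a \emph{minimal} closed invariant subset $\X$, and write $f_x$ for the map corresponding to $x\in\X$. The $f_x$ are quasiisometries with uniform constants, and
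\[ f_x(gg')=f_x(g)f_{xg}(g').\]
Fix an ergodic invariant probability measure on $\X$. It has full support, and we denote its integral by $\E$. Let $\mathcal A$ be the algebra of functions on $\X$ all of whose derivatives along $G$ exist and are continuous. By a \emph{form} we mean a Chevalley--Eilenberg cochain of $\fr g$ whose coefficients are smooth vectors of $L^2(\X)$. The following is a well-known version of the vanishing of reduced cohomology used in \cite{Sha}.

\begin{lemma}\label{lem:reduced}
A closed $1$-form of mean zero with values in a finite-dimensional nilpotent $\fr g$-module is an $L^2$-limit of exact forms.
\end{lemma}
\begin{proof}
Take a central series $1=G_0<\dots<G_n=G$ with one-dimensional quotients. By ergodicity, the functions of mean zero form the sum of the spaces $L^2(\X)^{G_{j-1}}\ominus L^2(\X)^{G_j}$. On such a space, $Y\in\fr g_j\setminus\fr g_{j-1}$ acts as an injective skew-adjoint operator commuting with $G$. On its spectral subspace $\{|Y|\ge\eps\}$, the Lie derivative $\dd\iota_Y+\iota_Y\dd$ is the sum of an invertible operator and a commuting nilpotent one. It is therefore invertible, and closed forms are exact there.
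\end{proof}

\subsection{Rescaling}
Choosing complements in the lower central series identifies $G$ with $\gr(G)$ and $H$ with $\gr(H)$ as manifolds. The product in $G$ of two elements of $B_r$ differs from their product in $\gr(G)$ by $O(r^{j-1})$ in the $j$-th layer, and the word length of $g$ is comparable to $|g|$ at large scale \cite{Gui}. The same holds in $H$. Hence the maps $F_{x,r}=\delta_{1/r}\circ f_x\circ\delta_r$, for $r\ge1$, satisfy
\begin{gather}
L^{-1}\dist(p,q)-O(r^{-c})\le\dist(F_{x,r}(p),F_{x,r}(q))\le L\dist(p,q)+O(r^{-c}),\label{eq:qi}\\
F_{x,r}(pq)\approx F_{x,r}(p)\,F_{x\delta_r(p),r}(q).\label{eq:cocycle}
\end{gather}
Products here are taken in the Carnot groups. The symbol $\approx$ denotes equality up to $O(r^{-c})$ for some $c>0$, uniformly in $x\in\X$ and for the other variables in bounded sets. It does not matter whether this error is measured by $\dist$ or by $\|\cdot\|$. Every sequence $F_{x_n,r_n}$ with $r_n\to\infty$ subconverges locally uniformly to an $L$-bilipschitz embedding.

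The map $g\mapsto\E f_x(g)_1$ is a homomorphism, so it has the form $g\mapsto Ag_1$ with $A$ linear. Lemma~\ref{lem:reduced}, applied to the derivative of the additive cocycle $f_x(g)_1-Ag_1$, shows that this cocycle has $L^2$-norm $o(|g|)$. So there is a sequence $r_n\to\infty$ such that, for almost every $x$, every limit of $F_{x,r_n}$ has first layer $A$. By Pansu's theorems $A$ extends to an isomorphism $\gr(G)\to\gr(H)$. Each of these limits equals this isomorphism, since a Lipschitz map fixing $1$ is determined by its first layer. We use $A$ to identify $\gr(G)$ and $\gr(H)$ with one Carnot group $N$. Then
\begin{equation}\label{eq:normal}
\E f_x(g)_1=g_1,\qquad\text{and}\qquad F_{x,r_n}\to\mathrm{id}_N\ \text{ for almost every }x.
\end{equation}

For a path $\gamma$ in the first layer of a Carnot group, let $\Hol(\gamma)$ be the endpoint of the horizontal curve that starts at $1$ and has the same velocity as $\gamma$.

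\begin{lemma}\label{lem:lift}
Let $F$ be a map between Carnot groups with $\dist(F(p),F(q))\le L\dist(p,q)+\beta$. Let $\gamma$ be a Lipschitz horizontal curve defined on $[0,1]$, and let $n\le1/\beta$. Then $F(\gamma(0))^{-1}F(\gamma(1))$ differs by $O(1/n)$ from the value of $\Hol$ on the polygon with vertices $F(\gamma(j/n))_1$. Moving these vertices by at most $\eps\le1/n$ changes that value by $O(n\eps)$.
\end{lemma}
\begin{proof}
Each of the $n$ increments of $F\circ\gamma$ has size $O(1/n)$, so it differs from its first layer by $O(n^{-2})$. Since all partial products are bounded, the errors in the factors add up.
\end{proof}

We mostly take $n$ to be a small power of $r$. The lemma then says that $F_{x,r}$ is determined up to $\approx$ by its first layer, both in $N$ and in its graded quotients.

\subsection{Tame directions}
\begin{definition}
Let $M\le N$ be a graded subgroup and $E\subset\fr n_1$ a subspace. We say that $f$ is \emph{tame along $M$ modulo $E$} if $F_{x,r}(p)_1\approx p_1$ in $\fr n_1/E$ for $p\in M$. The \emph{critical space} $\fr p$ is the smallest subspace modulo which $f$ is tame along $N$.
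\end{definition}

Tameness is preserved by intersecting subspaces $E$, so $\fr p$ exists. By \eqref{eq:cocycle}, it is also preserved by passing to the subgroup generated by finitely many subgroups $M$.

\begin{lemma}\label{lem:additive}
Let $Y\in\fr n_i$, let $\xi$ be a linear form on $\fr n_j$, and put $\psi_{x,r}(t)=\xi(F_{x,r}(tY)_j)$.
\begin{enumerate}
\item If $\psi_{x,r}(t+t')\approx\psi_{x,r}(t)+\psi_{x,r}(t')$, then $\psi_{x,r}(t)\approx\xi((tY)_j)$.
\item When $j=1$, the same conclusion holds if $\psi_{x,r}(t)=a_{x,r}t+O(t^2+r^{-c})$ for $|t|\le1$, uniformly in $x$ and $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\psi=\psi_{x,1}$. For $|t|\ge1$ we have $\psi(t)=O(|t|^{j/i})$ and $\psi(2t)-2\psi(t)=O(|t|^{j/i-c})$. Sum the latter estimate over dyadic scales, between $1$ and $t$ if $j>i$, and between $t$ and infinity if $j<i$. This gives $\psi(t)=O(|t|^{j/i-c})$, as required. If $j=i$, then $2^{-n}\psi(2^nt)$ converges, uniformly in $x$, to a linear function $a(x)t$, and $\psi(t)=a(x)t+O(|t|^{1-c})$. The function $a$ is continuous and equals $\xi(Y)$ almost everywhere by \eqref{eq:normal}, hence everywhere.

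(2) Restrict to $|t|\le\theta=r^{-c/2}$. This shows that $\psi_{x,r'}$, where $r'=\theta^{1/i}r$, is linear on $[-1,1]$ up to $O(\theta)$. So (1) applies.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $\fr j\subset\fr n$ be a graded ideal. Suppose that $f$ is tame modulo $\fr j_1$ along a graded subgroup with normal closure $M$. Then $F_{x,r}(m)\approx m$ in $N/J$ for $m\in M$, and $[\fr p,\fr m]\subset\fr j$.
\end{lemma}
\begin{proof}
We first show tameness along $M$. The algebra $\fr m$ is spanned by finitely many $\Ad_gY$, with $g\in B_1$ and $Y$ homogeneous in the given subgroup. Let $\Lambda=r^\eta$. Every element of $M\cap B_\Lambda$ is a product of boundedly many $ge^{tY}g^{-1}$ with $|t|\le C\Lambda^s$. Dilate this expression by $r/\Lambda$ and use \eqref{eq:cocycle} at scale $r\Lambda^s$. For $m\in M\cap B_r$ we find that $f_x(m)_1-m_1$ is $O(r/\Lambda+(r\Lambda^s)^{1-c})$ modulo $\fr j_1$. For small $\eta$ this is tameness along $M$.

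Now take values in $N/J$ and write $F=F_{x,r}$. Since $mp=p\cdot p^{-1}mp$, the maps $p\mapsto F(m)^{-1}F(mp)$ and $F$ have the same first layer up to $\approx$. By Lemma~\ref{lem:lift}, $F(mp)\approx F(m)F(p)$. In particular the values of $F$ on a homogeneous line of $\fr m$ commute up to $\approx$, and Lemma~\ref{lem:additive}(1) applies to all their coordinates. So $F(m)\approx m$ on these lines, and hence on $M$. Finally,
\[ mF(p)\approx F(p\cdot p^{-1}mp)\approx F(p)p^{-1}mp,\]
so that $F(p)p^{-1}$ commutes with $m$ up to $\approx$. For homogeneous $m$, the lowest component of this relation is $[F(p)_1-p_1,m]\approx0$. By minimality of $\fr p$ we get $[\fr p,m]\subset\fr j$.
\end{proof}

\section{A large ideal of tame directions}\label{sec:tame}

For $\lambda\in\fr n_\ell^*$, extended by zero on the other layers, let $\fr n^\lambda$ be the largest ideal contained in $\ker\lambda$. It is graded. The purpose of this section is to prove the following.

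\begin{proposition}\label{prop:z}
Let $\ell\ge3$ and $0\ne\lambda\in\fr n_\ell^*$, and denote images in $\bar N=N/N^\lambda$ by a bar. There is a graded ideal $\fr z\subset\fr n$ such that $\bar{\fr z}$ contains its own centraliser in $\bar{\fr n}$, and $\bar F_{x,r}(z)\approx\bar z$ for $z\in Z=\exp\fr z$.
\end{proposition}

For a subspace $W\subset\fr n_1$, let $S_W$ be the subgroup it generates. Call $W$ \emph{invariant} if $f$ is tame along $S_W$ modulo $W$. In that case $F_{x,r}$ maps $S_W$ into $S_W$ up to $\approx$, by Lemma~\ref{lem:lift}.

\subsubsection*{Strategy of the proof}
We climb a maximal chain of invariant subspaces of $\fr p$. A step $W_0\subset W$ can be refined unless $W$ is almost normal (\S\ref{sub:transverse}). It can also be refined if $S_W$ has class at least three, by one of two arguments according to whether the triple bracket is semistable (\S\ref{sub:semi}) or unstable (\S\ref{sub:un}). In \S\ref{sub:end} we conclude that $\fr p$ generates an abelian ideal of $\bar{\fr n}$, and we take $\bar{\fr z}$ to be its centraliser.

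\subsection{Transverse directions}\label{sub:transverse}
For a smooth probability density $\chi$ supported in $B_1$ and a small $\eta>0$, put
\begin{equation}\label{eq:average}
\tilde\phi(q)=\int\chi(p)\,\phi(\delta_{r^{-\eta}}(p)\,q)\,\dd p.
\end{equation}
This operation commutes with right translations. On bounded sets it only involves points within $O(r^{-\eta/s})$ of $q$, and the derivatives of $\tilde\phi$ of order $n$ are $O(r^{ns\eta})$ times a local bound for $\phi$. The next lemma exploits the divergence of the leaves of a preserved foliation, an idea used for exact maps in \cite{Xie}.

\begin{lemma}\label{lem:leaf}
If $W$ is invariant, then $f$ is tame along $S_W$ modulo $W'=\{Y\in W:[Y,\fr n_1]\subset[W,W]\}$.
\end{lemma}
\begin{proof}
For $p\in N$ write $p_1=a+b$ with $a\in W^\perp$ and $b\in W$, and let $z=p_2-\frac12[a,b]\in\fr n_2/[W,W]$. The functions $a$ and $z$ are invariant under right multiplication by $S_W$. Under right multiplication by an element of $B_\eps$ their increments satisfy
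\begin{equation}\label{eq:incr}
\Delta z=[\tfrac12a+b,\Delta a]+O(\eps^2).
\end{equation}
Compose $a$ and $z$ with $F=F_{x,r}$, and let $\tilde a$ and $\tilde z$ be their averages. Fix $Y\in W$ and put $b(t)=b(F(tY))$.

By invariance of $W$, right translation by $e^{tY}$ preserves $\tilde a$ and $\tilde z$ up to $\approx$. If $\eta$ is small, this holds in $C^1$. So for $X\in\fr n_1$, viewed as a left-invariant vector field,
\[X\tilde a(e^{tY})\approx P_X(t):=(\Ad_{e^{tY}}X)\tilde a(1),\qquad X\tilde z(e^{tY})\approx R_X(t):=(\Ad_{e^{tY}}X)\tilde z(1).\]
These are polynomials in $t$ of degree less than $s$. Average \eqref{eq:incr} over steps in the direction $X$ whose length is the error term of \eqref{eq:qi}. For $|t|\le1$ this gives $P_X(t)=O(1)$ and $R_X(t)\approx[b(t),P_X(t)]$. Thus both polynomials have bounded coefficients. Since $b(t)=O(|t|+r^{-c})$, we get
\begin{equation}\label{eq:leaf}
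[b(t),P_X(0)]=tR_X'(0)+O(t^2+r^{-c}).
\end{equation}

Now $P_X(0)$ is the $W^\perp$-component of $-\int (X\chi)\,(F_{x,r^{1-\eta}})_1$. For a bilipschitz embedding in place of $F_{x,r^{1-\eta}}$, this integral is an invertible linear function of $X$ when $\chi$ is concentrated near a point of differentiability. By compactness, for large $r$ we can therefore choose $\chi$ in a fixed finite set so that $X\mapsto P_X(0)\in W^\perp$ has a uniformly bounded right inverse. Then \eqref{eq:leaf} shows that Lemma~\ref{lem:additive}(2) applies to every linear form vanishing on $W'$.
\end{proof}

The next two subsections prove the following statement.

\begin{lemma}\label{lem:refine}
Let $W_0\subset W$ be invariant subspaces such that $[W_0,W]$ is central and $[W,[W,W]]\ne0$. Then there is an invariant subspace strictly between $W_0$ and $W$.
\end{lemma}

Put $S=S_W$ and $E=W/W_0$. The trilinear forms $\xi([a,[b,c]])$, for $\xi\in\fr s_3^*$, descend to $E$ and make up a nonzero space $\mathcal T$. In particular $\dim E\ge2$. Call $\mathcal T$ \emph{unstable} if $0$ lies in the closure of the $\mathrm{SL}(E\otimes\C)$-orbit of its Pl\"ucker vector, and \emph{semistable} otherwise.

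In \S\ref{sub:semi} and \S\ref{sub:un} we restrict $f_x$ and $F_{x,r}$ to $S$ and compose them with a graded linear projection onto $\fr s$, keeping the same notation. These self-maps of $S$ satisfy \eqref{eq:qi} and \eqref{eq:cocycle} with new constants.

\subsection{The semistable case}\label{sub:semi}
Assume that $\mathcal T$ is semistable. In this subsection a bar denotes the image in the quotient $\bar S$ of $S$ by the normal closure of $W_0$. Its first layer is $E$. For $V\colon S\to\bar{\fr s}$, let $\mathcal DV$ be the collection of the expressions
\[XV_{j+1}+[\bar X,V_j]\qquad(X\in W,\ j\ge1).\]
The equation $\mathcal DV=0$ is the linearised contact condition. The following finite type property rests on the rank one criterion of Tanaka's theory; see \cite{Tan,OW}.

\begin{lemma}\label{lem:finite}
Every left-invariant derivative of $V$ of sufficiently large homogeneous degree is a linear combination of left-invariant derivatives of the components of $\mathcal DV$. In particular, distributional solutions of $\mathcal DV=0$ are polynomials of bounded degree.
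\end{lemma}
\begin{proof}
Let $\mathcal M$ be the quotient of the module $U(\fr s)\otimes\bar{\fr s}^*$ of differential expressions in $V$ by the submodule generated by $\mathcal DV$. It is graded, the coordinates of $V_j$ having degree $-j$. We must show that $\dim\mathcal M<\infty$.

Suppose that $\mathcal M/[\fr s,\fr s]\mathcal M$, a module over the symmetric algebra of $W$, has infinite dimension. By the Nullstellensatz there are a complex covector $\xi\ne0$ and $0\ne V\in\bar{\fr s}\otimes\C$ with $\xi(X)V_{j+1}+[\bar X,V_j]=0$ for all $X$ and $j$. Then $Y=V_1\neq0$. Each $t\in\mathcal T$ satisfies $t(a,b,Y)=c_t\,\xi(a)\xi(b)$, and so $t(Y,\cdot,\cdot)=0$ by the Jacobi identity. If all $c_t$ vanish, give $Y$ weight $1$ and a complement weight $0$. Otherwise $\xi$ descends to $E\otimes\C$ and $\xi(Y)=0$. In that case give weight $2$ to $Y$, weight $0$ to a complement of $Y$ in $\ker\xi$, and weight $-1$ to a vector outside $\ker\xi$. In both cases the weights have positive sum, while every nonzero coefficient of every $t$ has total weight at most $0$. Subtracting the mean weight shows that $\mathcal T$ is unstable, a contradiction.

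Finite dimensionality passes from $\mathcal M/[\fr s,\fr s]\mathcal M$ to $\mathcal M$ for any finitely generated graded module, by induction on $\dim[\fr s,\fr s]$. Indeed, let $T\ne0$ be a bracket in the last layer. By induction $\mathcal M/T\mathcal M$ has finite dimension, so $\mathcal M$ is finitely generated over $\R[T]$. On $\mathcal M\otimes_{\R[T]}\R(T)$ the scalar $T$ is a commutator, so it has trace zero. Hence $\mathcal M$ is a torsion module and has finite dimension.
\end{proof}

For a map $F$ with values in $S$, write $u=\bar F_1$ and define the \emph{excess}
\[\exc_F(p,\rho)=\rho^{-1}\min_{A,b}\ \sup_{q\in B(p,\rho)}\|u(q)-Aq_1-b\|,\]
where $A\colon W\to E$ is linear and $b\in E$. We call a minimising $A$ a \emph{slope}. The slopes on two nested balls of comparable radii differ by at most a constant times the excess of the larger ball. The next proof, like that of Lemma~\ref{lem:campanato}, follows Simon's scaling method \cite{Sim}.

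\begin{lemma}\label{lem:decay}
There is $\eps_0>0$ with the following property. Let $F\colon B_1\to S$ be an $(L,\beta)$-quasiisometric embedding, $\beta>0$, such that $\exc_F(p,\rho)\le\eps_0$ whenever $\beta\le\rho\le1-|p|$. Then
\[\exc_F(1,\rho)\le\rho^{1/4}+(\beta/\rho)^{1/4}\qquad(\beta\le\rho\le1).\]
\end{lemma}
\begin{proof}
Take counterexamples with $\eps_0\to0$. In each of them choose a ball where the ratio of $\exc_F(p,\rho)$ to $(\rho/(1-|p|))^{1/4}+(\beta/\rho)^{1/4}$ is at least $1$ and at least half of its supremum. Let $\eps_n\to0$ be the excess of this ball, and rescale the ball to $B_1$. We obtain $(L,\beta_n)$-quasiisometric embeddings $F_n$ of balls exhausting $S$, with $\beta_n\le\eps_n^4$, on which
\[\exc_{F_n}(p,R)\le C\eps_n\max(R,R^{-1})^{1/4}\qquad(R\ge\beta_n).\]
Write $u_n(q)=A_nq_1+b_n+\eps_nv_n(q)$, with $A_n,b_n$ optimal on $B_1$. Comparing slopes at dyadic scales gives $\|v_n(q)\|\le C(1+|q|)^{5/4}$ and, on bounded sets, $\|v_n(p)-v_n(q)\|\le C\max(\dist(p,q),\beta_n)^{3/4}$. So $v_n$ subconverges to a function $v$ which is not affine in $q_1$. In view of its growth, $v$ is not a polynomial.

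We may assume that $A_n\to A$. After left translation the $F_n$ subconverge to a bilipschitz embedding, so $A$ is an automorphism of $S$ followed by the projection to $E$. Changing coordinates in the source, we assume that $A$ is the projection.

Iterated Young integrals make $\Hol$, taken in $\bar S$, a continuous polynomial on the space of $\frac23$-H\"older paths in $E$. Let $\gamma$ be a Lipschitz horizontal loop in $S$, and let $[\cdot]_n$ denote polygonal interpolation with mesh comparable to $\beta_n$. By Lemma~\ref{lem:lift}, $\Hol([u_n\circ\gamma]_n)=o(\eps_n)$. Expanding in $\eps_n$ gives
\[D\Hol(A\gamma_1)(v\circ\gamma)=-\lim\eps_n^{-1}\Hol([A_n\gamma_1]_n).\]
The right side does not change when $\gamma$ is left translated. So the left side vanishes for all loops when $v$ is replaced by $v'=v(g\,\cdot)-v$, for any $g\in S$. This says that integrating the equations $\mathcal DV=0$ along horizontal paths, with $V_1=v'$, gives a single-valued function $V$. By Lemma~\ref{lem:finite}, every $v'$ is a polynomial of bounded degree. Hence $v$ is a polynomial, a contradiction.
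\end{proof}

Lemma~\ref{lem:decay} assumes small excess at all scales. To obtain this we work near a derivative of maximal norm. This device is familiar from differentiability theory \cite{Pre}; extreme first-layer maps of quasiisometries are also used in \cite{MST}.

\begin{lemma}\label{lem:bubble}
Let $F\colon S\to S$ be a bilipschitz embedding and let $A\colon W\to E$ be linear. Suppose that the horizontal derivative satisfies $\|Du\|\le\|A\|$ almost everywhere, and that $\|u(pq)-u(p)-Aq_1\|\le C(1+|q|)^{3/4}$ for all $p,q$. Then $Du=A$ almost everywhere.
\end{lemma}
\begin{proof}
By considering a blow-down, we may again assume that $A$ is the projection. The function $\nu=\langle A,A-Du\rangle$ satisfies $2\nu\ge\|Du-A\|^2$. Let $e(R)$ be the supremum of its averages on balls of radius $R$. Integration by parts against a cutoff function gives $e(R)=O(R^{-1/4})$.

Suppose that $\nu\ne0$. By nearly maximising $R^{1/8}e(R)$ on $[n,\infty)$, choose $R_n\to\infty$ with $e(\Lambda R_n)\le2\Lambda^{-1/8}e_n$ for all $\Lambda\ge1$, where $e_n=e(R_n)>0$. Rescale to $B_1$ a ball of radius $R_n$ on which the average is at least $e_n/2$. Write the rescaled map to $\bar S$ as $p\mapsto\bar p\exp V_n(p)$. Compose it with the left translation, found layer by layer, which makes $\int_{B_1}V_n=0$. Then $V_n\to0$ locally uniformly, and the contact condition reads
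\[XV_n+[\bar X,V_n]=\frac{\ad V_n}{1-e^{-\ad V_n}}\,(Du_n-A)X\qquad(X\in W).\]
In particular $\|\mathcal DV_n\|\le C\|V_n\|\,\|Du_n-A\|$ on bounded sets.

The Poincar\'e inequality \cite{Jer}, applied layer by layer, bounds $V_n/\sqrt{e_n}$ in the local horizontal Sobolev space $W^{1,2}$. So this sequence subconverges in $L^2_{\rm loc}$ to a solution of $\mathcal DV=0$, which is a polynomial. The averages of $\|DV_1\|^2$ on $B_\Lambda$ tend to zero, so $V_1$ is constant. The equation and $\int_{B_1}V=0$ now give successively $V_1=0$, $V_2=0$, and so on. Consequently $\mathcal DV_n/e_n\to0$ in $L^1_{\rm loc}$.

The positive functions $\nu_n/e_n$ subconverge to a measure which charges the closed unit ball. They are linear combinations of first derivatives of $V_n/e_n$, so this measure has polynomial density by Lemma~\ref{lem:finite}. But its averages on $B_\Lambda$ tend to zero, a contradiction.
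\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refine} in the semistable case]
Let $\mathcal F$ be the compact set of all limits of maps $F_{x_n,r_n}$ with $r_n\to\infty$. It is stable under changes of base point and of scale, so it contains the Pansu derivatives of its elements. Among the maps $W\to E$ induced by automorphisms in $\mathcal F$, choose $A$ of maximal norm. Then $\|Du\|\le\|A\|$ almost everywhere for every element of $\mathcal F$. Let $\Delta(x,r)=\sup_{q\in B_3}\|u_{x,r}(q)-Aq_1\|$. Fix a small $c_1>0$ such that the errors in \eqref{eq:qi} and \eqref{eq:cocycle} are $o(r^{-c_1})$ for the distance.

\emph{Step 1. There are $\kappa>0$ and $r_0$ such that, if $r\ge r_0$ and $\Delta(x,r)\le\kappa$, then $F_{x,r}$ has excess less than $\eps_0$ on every ball $B(p,\rho)$ with $|p|\le\frac12$ and $r^{-c_1}\le\rho\le1$.}

Take counterexamples $F_n$ with $r\to\infty$ and $\Delta\to0$. Among the balls with $|p|\le2$, $r^{-c_1}\le\rho\le1$ and excess at least $\eps_0$, let $B(p_n,\rho_n)$ maximise $\sqrt\rho-|p|$. Then $\rho_n\to0$ and $|p_n|\le\frac12+o(1)$. For $R\le1$, every ball centred in $B(p_n,R)$ whose radius lies in $((\sqrt{\rho_n}+R)^2,1]$ has excess less than $\eps_0$. Apply Lemma~\ref{lem:decay} on $B(p_n,R)$, with $R=\max(\sqrt{\rho_n},\rho^{2/3})$ and smallest scale $5R^2$. We obtain
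\[\exc_{F_n}(p_n,\rho)\le C\big(\rho^{1/12}+(\rho_n/\rho)^{1/4}\big)\qquad(\rho_n\le\rho\le1),\]
the bound being trivial when $\rho<5R^2$. Sum this over dyadic radii and use $\Delta\to0$. The slope on $B(p_n,\Lambda\rho_n)$ is then within $C\Lambda^{-1/4}+o(1)$ of $A$.

Rescaling $B(p_n,\rho_n)$ to $B_1$ gives a limit $F\in\mathcal F$ with $\exc_F(1,1)\ge\eps_0$, whose excess is at most $\eps_0$ on all balls of radius at least $2$. Lemma~\ref{lem:decay}, on arbitrarily large balls, gives $\exc_F(p,R)\le CR^{-1/4}$ for all $p$ and $R\ge2$. So the slopes of $F$ converge at this rate, and their limit is $A$. Lemma~\ref{lem:bubble} shows that $F$ has zero excess, a contradiction.

\emph{Step 2.} Let $\eps(x,r)$ be the excess of $F_{x,r}$ on $B_1$. Under the assumptions of Step 1, Lemma~\ref{lem:decay} gives $\eps(x,\rho r)\le C\rho^{1/4}$ for $r^{-c_1/2}\le\rho\le1$. Hence, if $\Delta(x,\cdot)\le\kappa$ on an interval $[r,R]$ with $r\ge r_0$, then
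\begin{equation}\label{eq:two-sided}
\eps(x,r')\le C\big(r'^{-c}+(r'/R)^{1/4}\big)\qquad(r\le r'\le R).
\end{equation}
Choose $x_n$ and $R_n\to\infty$ with $\Delta(x_n,R_n)\to0$. For fixed $\theta>0$, we have $\Delta(x_n,\cdot)\to0$ uniformly on $[\theta R_n,R_n]$. As long as $\Delta(x_n,\cdot)\le\kappa$ on $[r,R_n]$, summing \eqref{eq:two-sided} gives $\Delta(x_n,r)\le C(r^{-c}+\theta^{1/4})+o(1)$. This is less than $\kappa$ if $\theta$ is small, $n$ is large, and $r$ exceeds a constant $r_1\ge r_0$. By continuity in $r$, the estimate \eqref{eq:two-sided} holds on $[r_1,R_n]$ for all large $n$.

The same argument applies to $x_ng$ for each fixed $g\in G$, with the same constants. If $x$ is a limit point of $(x_n)$, we thus have $\eps(xg,r)\le Cr^{-c}$ for all $g$ and all $r\ge r_1$. By minimality this holds on all of $\X$. By Lemma~\ref{lem:additive}, $f$ is tame along $S$ modulo $W_0$. So every subspace between $W_0$ and $W$ is invariant, and $\dim E\ge2$.
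\end{proof}

\subsection{The unstable case}\label{sub:un}
We use the following facts. An unstable vector in a real algebraic representation of $\mathrm{SL}(E)$ has an optimal destabilising one-parameter subgroup defined over $\R$, and all its optimal subgroups determine the same parabolic subgroup \cite[\S\S3--4]{Kem}. Such a subgroup is also optimal for the limit, in projective space, of the vector under that subgroup \cite[Proposition 1.9]{RR}.

If $\mathcal T$ is unstable, we thus obtain a nonzero traceless real diagonalisable endomorphism $D$ of $E$ with the following property. Put $\mathcal T_\tau=(e^{\tau D})^*\mathcal T$ and $\mathcal T_\infty=\lim_{\tau\to\infty}\mathcal T_\tau$. Then, for each $\tau\in[0,\infty]$,
\begin{equation}\label{eq:kempf}
\text{the stabiliser of $\mathcal T_\tau$ in $\mathrm{GL}(E)$ preserves all the subspaces }\textstyle\bigoplus_{b\ge a}\ker(D-b).
\end{equation}

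\begin{proof}[Proof of Lemma~\ref{lem:refine} in the unstable case]
Split $W=W_0\oplus E$, and extend $D$ by letting it act on $W_0$ as a scalar larger than its eigenvalues on $E$. Write $\fr s=\fr f/\fr a$, with $\fr f$ free nilpotent on $W$. Let $\fr s^\tau=\fr f/e^{-\tau D}\fr a$, and define $\fr s^\infty$ using the limit of these ideals in the Grassmannian. The groups $S^\tau$, for $\tau\in[0,\infty]$, are Carnot groups with first layer $W$ and space of trilinear forms $\mathcal T_\tau$. We realise them on one graded vector space with continuously varying brackets. Their norms $|\cdot|_\tau$ are then uniformly equivalent. For finite $\tau$, the isomorphism $e^{\tau D}\colon S^\tau\to S$ is $e^{C\tau}$-bilipschitz.

Let $f_x^\tau=e^{-\tau D}f_xe^{\tau D}$, and let $L_1$ be a sufficiently large multiple of $L$. We claim that there is $\Lambda$ such that, for all integers $\tau\ge0$,
\begin{equation}\label{eq:elongate}
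|f^\tau_x(p)|_\tau\le L_1\max(|p|_\tau,\Lambda^{\tau+1})\qquad(x\in\X,\ p\in S^\tau).
\end{equation}
This holds for $\tau=0$. If the claim fails, then along a sequence $\Lambda\to\infty$ it holds for some $\tau$ and fails for $\tau+1$ at some $x,p$. Put $R=\max(|p|_{\tau+1},\Lambda^{\tau+2})$, so that $e^{C\tau}R^{-c}\to0$. By \eqref{eq:cocycle} and \eqref{eq:elongate}, the maps $\delta_{1/R}f_x^\tau\delta_R$ subconverge to a Lipschitz self-map $F$ of $S^{\tau_*}$, where $\tau_*=\lim\tau$. Let $g$ be a Pansu derivative of $F$.

First, $g$ is invertible. Otherwise there is a ball $\Omega$ whose image has a neighbourhood $\Omega'$ with $\operatorname{vol}\Omega'/\operatorname{vol}\Omega$ as small as we like. Transport both sets to $S$ by $e^{\tau D}\delta_R$, which preserves this ratio. On the first set, $f_x$ is an $(L,\beta)$-quasiisometric embedding with $\beta=C(Re^{C\tau})^{1-c}$, which is negligible compared with $Re^{-C\tau}$. The $\beta$-balls around the images of a maximal $3L\beta$-separated subset are disjoint and lie in the second set. This bounds the ratio from below in terms of $L$ and $S$ alone, a contradiction.

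Next, $gW_0\subset W_0$, because $W_0$ is invariant and $e^{C\tau}R^{-c}\to0$. The map induced on $E$ stabilises $\mathcal T_{\tau_*}$. By \eqref{eq:kempf}, the block of $g$ from $\ker(D-a)$ to $\ker(D-b)$ vanishes when $b<a$. When $b\ge a$, this block has norm at most $CL$, by \eqref{eq:qi} and since $e^{\tau(a-b)}\le1$. Therefore $e^{-D}Fe^D$ is a $CL$-Lipschitz self-map of $S^{\tau_*+1}$, with $C$ independent of $L_1$. This contradicts the failure of \eqref{eq:elongate} for $\tau+1$ and proves the claim.

Let $a$ be the largest eigenvalue of $D$ on $E$, and let $Y$ be a unit vector of its eigenspace $E_a$. For large $|t|$, apply \eqref{eq:elongate} with the largest $\tau$ such that $\Lambda^{\tau+1}e^{a\tau}\le|t|$. The component of $f_x(tY)_1$ in $\ker(D-b)$, for $b<a$, is then $O(e^{-(a-b)\tau}|t|)=O(|t|^{1-c})$. So $W_0\oplus E_a$ is invariant, and $0\ne E_a\ne E$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:z}}\label{sub:end}
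Let $\fr i_2$ be the space of central elements of $\fr n_2$, and let $\fr i_1=\{Y\in\fr n_1:[Y,\fr n_1]\subset\fr i_2\}$. By the Jacobi identity, $\fr i=\fr i_1\oplus\fr i_2$ is an ideal. Let $\fr P$ be the ideal generated by $\fr p$.

\begin{lemma}\label{lem:abelian}
We have $[\fr P,\fr P]\subset\fr i$.
\end{lemma}
\begin{proof}
Let $W_0\subset\fr p$ be maximal among the invariant subspaces such that $f$ is tame along $S_{W_0}$ modulo $\fr i_1$. By Lemma~\ref{lem:normal}, $\fr p$ centralises modulo $\fr i$ the ideal generated by $W_0$. So it suffices to show that $W_0=\fr p$.

Suppose not. Since $\fr p$ is invariant, there is a minimal invariant $W$ with $W_0\subsetneq W\subset\fr p$. We have $[W_0,W]\subset\fr i_2$, so $[W,[W,W]]=0$ by Lemma~\ref{lem:refine}. By Lemma~\ref{lem:leaf}, every subspace between $W_0+W'$ and $W$ is invariant. Hence $\dim W/W_0=1$ or $W=W_0+W'$. Moreover $[\fr n_1,[W',W']]\subset[[W,W],W']=0$. In both cases it follows that $[W,W]\subset\fr i_2$, and so $W'\subset\fr i_1$. Then Lemma~\ref{lem:leaf} contradicts the maximality of $W_0$.
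\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:z}]
Since $\ell\ge3$, we have $\fr i\subset\fr n^\lambda$, so $\bar{\fr P}$ is abelian. Let $\fr z$ be the ideal generated by the homogeneous $Y$ of degree less than $\ell$ with $[\bar Y,\bar{\fr P}]=0$. Its image is nonzero: it contains $\bar{\fr p}$, and equals $\bar{\fr n}$ if $\bar{\fr p}=0$. The last layer $\bar{\fr n}_\ell$ is a line contained in every nonzero graded ideal. So $\bar{\fr z}$ is the whole centraliser of $\bar{\fr P}$. As it contains $\bar{\fr P}$, it contains its own centraliser.

By Lemma~\ref{lem:normal} it remains to show that $f$ is tame modulo $\fr n^\lambda_1$ along each such line $\R Y$. Write $\bar F_{x,r}(p)=\bar p\exp V(p)$ and $\phi=\lambda(V)$. By Lemma~\ref{lem:lift}, $V$ takes values in $\bar{\fr P}$ up to $\approx$. Since $\bar{\fr P}$ is abelian, \eqref{eq:qi} and \eqref{eq:cocycle} give
\begin{equation}\label{eq:jet}
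\phi(pq)=\lambda(\Ad_{\bar q}^{-1}V(p))+O(|q|^\ell+r^{-c}).
\end{equation}
Let $i<\ell$ be the degree of $Y$. Cutting $e^{tY}$ into $n$ equal steps gives $\phi(pe^{tY})-\phi(p)=O(n^{1-\ell/i}+nr^{-c})$. Hence $\phi(pe^{tY})\approx\phi(p)$.

Apply \eqref{eq:average} with $\eta$ small; the averages again satisfy \eqref{eq:jet}. Consider the Taylor terms of homogeneous degree $\ell-1$ of $q\mapsto\tilde\phi(e^{tY}q)$ at $q=1$. By \eqref{eq:jet} on the ball $|q|\le r^{-\sqrt\eta}$, they agree up to $\approx$ with $q\mapsto\lambda(\Ad_{\bar q}^{-1}V_1(e^{tY}))$. This function determines $V_1(e^{tY})$, by the definition of $\fr n^\lambda$. On the other hand, they agree up to $\approx$ with the corresponding terms of $q\mapsto\tilde\phi(e^{tY}qe^{-tY})$, which are polynomials in $t$ of bounded degree. So the bounded function $V_1(e^{tY})$ is such a polynomial up to $\approx$, and Lemma~\ref{lem:additive}(2) applies.
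\end{proof}

\section{Reduction of the cocycle}\label{sec:reduction}

Let $H\to Q$ be a surjection onto a Carnot group. It induces a graded surjection $N\to Q$. Let $h_x\colon G\to Q$ be the composite of $f_x$ with $H\to Q$. The \emph{gauge transformation} by $b\in\mathcal A\otimes\fr q$ replaces $h_x(g)$ with $e^{-b(x)}h_x(g)e^{b(xg)}$. It changes the rescaled maps only by $O(1/r)$, and it does not change $\E h_x(g)_1$.

Choose a graded ideal $\fr k\subset\fr q$ of minimal dimension such that, after a gauge transformation, $h_x$ is independent of $x$ modulo $K=\exp\fr k$. Perform this transformation. Modulo $K$, the cocycle is now a homomorphism $\psi\colon G\to Q/K$. By \eqref{eq:normal}, its associated graded map is the surjection $N\to Q/K$. Let $\fr c\subset\fr c_2$ be the centre and the second centre of $\fr k$. We prove the following.

\begin{proposition}\label{prop:reduction}
We have $[\fr q,\fr k]\subset\fr c_2$. Moreover, for every $\eps>0$, the image of $\log(h_{x'}(g)^{-1}h_x(g))$ in $\fr k/\fr c_2$ is $O((1+|g|)^\eps)$, uniformly in $x,x'\in\X$.
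\end{proposition}

Membership in $\fr c_2$ is detected by the forms $\lambda([X,[X',\cdot]])$, where $X,X'\in\fr k$ and $0\neq\lambda\in\fr q_\ell^*$ with $\ell\ge3$. We fix such a $\lambda$ and divide $\fr q$ by the largest ideal in $\ker\lambda$. Thus, \emph{in this section, $Q$ is the group $\bar N$ of Proposition~\ref{prop:z}}. By lifting gauge transformations, we see that the following form of minimality survives in the quotient.
\begin{enumerate}
\item[(M)] No gauge transformation by an element of $\mathcal A\otimes\fr k$ makes $h_x$ independent of $x$ modulo a graded ideal strictly contained in $\fr k$.
\end{enumerate}

\subsubsection*{Strategy of the proof}
On a ball of radius $r$, the $\lambda$-component of the cocycle deviates from a homomorphism by $O(r^\ell)$. We stretch the ball gradually in certain directions, and we use a Liouville theorem to show that the same bound persists. Proposition~\ref{prop:z} makes the nonlinear terms negligible during this process. For sufficiently stretched boxes, the bound forces some brackets to vanish.

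\subsection{Weighted boxes}
Consider a finite list of homogeneous elements of $\fr n$, called \emph{letters}, with positive rational weights. The list always contains the \emph{basic letters}. These are a basis of $\fr n_1$ with weight $1$, and a homogeneous basis of $\fr z$ in which an element of degree $i$ has weight $(1+\eta)i$. Here $\eta\in(0,1)$ is a small rational number, fixed in Lemma~\ref{lem:start}. The other letters have weights depending on a rational parameter $\tau\ge\frac12$. They are homogeneous lifts to $\fr n$ of one of the following two families.
\begin{enumerate}
\item[(I)] A homogeneous basis of $\fr y=\{Y\in\fr q:\lambda([Y,\fr k])=0\}$, with weight $\tau<\ell$.
\item[(II)] A homogeneous basis of $\fr k$, with weight $\tau<\ell/2$. In addition, for each element $Y$ of this basis, a homogeneous $Y'\in\fr k$ of weight $2\tau$ such that $\lambda([Y,[Y,V]])=\lambda([Y',V])$ for all $V\in\fr k$.
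\end{enumerate}
The existence of the elements $Y'$ will be deduced from case (I).

Let $\Gamma$ be the free nilpotent Lie group of class $s$ on the letters, and let $\pi\colon\Gamma\to N\to Q$ be the evaluation map. The Lie algebra of $\Gamma$ has two compatible gradings, by weight and by degree. Fix a basis $(e_j)$ of iterated brackets of letters, with weights $w_j$, and let $\Omega_r=\{\sum t_je_j:|t_j|\le r^{w_j}\}$. On $\Gamma$, the symbol $\delta_r$ denotes the dilation for the weights. Each element of $\Omega_r$ is a product of boundedly many powers of letters lying in $\Omega_{Cr}$.

For $V\in\fr q$ define a polynomial on $\Gamma$, and norms for $r\ge1$, by
\[\hat V(q)=\lambda(\Ad_{\pi(q)}^{-1}V),\qquad\|V\|_r=\sup_{\Omega_r}|\hat V|.\]
These polynomials have bounded degree, so $\|V\|_{2r}\le C\|V\|_r$. Hence $\Ad_{\pi(q)}$, and therefore its logarithm $\ad\pi(q)$, is uniformly bounded for $\|\cdot\|_r$ when $q\in\Omega_r$. Let $\fr k^{\le a}$ and $\fr k^{<a}$ consist of those $V\in\fr k$ for which $\hat V$ has weight at most $a$, respectively less than $a$. They are graded ideals of $\fr q$, and $[\fr q,\fr k^{\le a}]\subset\fr k^{<a}$.

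\begin{lemma}\label{lem:bracket}
If $\|V\|_r\le r^\ell$, then $V$ lies in the scalar multiple $Cr^{-\eta}\pi(\Omega_r)$. Consequently, for all $V,V'\in\fr q$,
\[\|[V,V']\|_r\le Cr^{-\ell-\eta}\|V\|_r\|V'\|_r.\]
\end{lemma}
\begin{proof}
The polynomial $\hat V_i$ is the part of $\hat V$ of degree $\ell-i$, so we may assume that $V\in\fr q_i$. Since $\ker\lambda$ contains no nonzero ideal, $V$ is determined by the restriction of $\hat V$ to the subgroup generated by the basis of $\fr n_1$. By homogeneity, $\|V\|\le Cr^{i-\ell}\|V\|_r\le Cr^i$. Apply the same inequality to $r^{(1+\eta)j}[Y,V]$, where $Y$ is the image of a basic letter from $\fr z_j$. This gives $\|[Y,V]\|\le Cr^{i-\eta}$.

So $V$ lies within $Cr^{i-\eta}$ of the centraliser of $\bar{\fr z}$, which is contained in $\bar{\fr z}$. The elements of $\fr q_i$ of norm $O(r^{i-\eta})$ and the elements of $\bar{\fr z}_i$ of norm $O(r^i)$ both lie in $Cr^{-\eta}\pi(\Omega_r)$.
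\end{proof}

A \emph{marking} is a homomorphism $\rho\colon\Gamma\to G$ such that $\psi\rho=\pi$ modulo $K$ and $\rho(\Omega_{Cr})\supset B_r$ for all $r\ge1$. Given a marking, write $xp=x\rho(p)$ and put
\[U_x(p)=\log\big(\pi(p)^{-1}h_x(\rho(p))\big)\in\fr k,\qquad\Phi_x=\lambda(U_x).\]
The cocycle identity becomes
\begin{equation}\label{eq:U}
\exp U_x(pq)=\exp\big(\Ad_{\pi(q)}^{-1}U_x(p)\big)\exp U_{xp}(q).
\end{equation}
The \emph{exponent} $\sigma(\rho,\tau)$ is the infimum of the $\sigma$ for which $\|U_x(p)\|_r=O(r^\sigma)$ uniformly in $x\in\X$ and $p\in\Omega_r$. Letting $r\to\infty$ with $p$ fixed shows that $U$ takes values in $\fr k^{\le\sigma(\rho,\tau)}$. By (M),
\begin{equation}\label{eq:weight}
\fr k=\fr k^{\le\sigma(\rho,\tau)}.
\end{equation}
If $\sigma(\rho,\tau)<\ell+\eta/4$, then Lemma~\ref{lem:bracket} and the Baker--Campbell--Hausdorff formula give
\begin{equation}\label{eq:linear}
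\|U_x(pq)-\Ad_{\pi(q)}^{-1}U_x(p)-U_{xp}(q)\|_r=O(r^{\ell-\eta/2})\qquad(p,q\in\Omega_r).
\end{equation}
In particular, for such $p$ and $q$,
\begin{equation}\label{eq:Phi}
\Phi_x(pq)=\widehat{U_x(p)}(q)+\Phi_{xp}(q)+O(r^{\ell-\eta/2}).
\end{equation}

\begin{lemma}\label{lem:start}
If $\eta$ is small enough, there is a marking with $\sigma(\rho,\frac12)\le\ell$.
\end{lemma}
\begin{proof}
The map $\psi$ sends $C^i\fr g$ onto $C^i(\fr q/\fr k)$. So we obtain a marking by sending each letter to itself, viewed in $\fr g$, plus suitable terms of higher degree.

For $\tau=\frac12$, the weight of a letter is at most its degree, except for the basic letters from $\fr z$. Hence the image in $N$ of $p\in\Omega_r$ lies in $zB_{Cr}$ for some $z\in Z$ with $|z|\le Cr^{1+\eta}$. The point $\rho(p)$ lies within $Cr^{(1+\eta)(1-c)}$ of this image, and by Proposition~\ref{prop:z} the point $h_x(z)$ lies within the same distance of $\bar z$. Here $c$ does not depend on $\eta$, and we choose $\eta$ with $(1+\eta)(1-c)\le1$. Then $\exp U_x(p)\in B_{Cr}$. By \eqref{eq:U}, also $\exp(\Ad_{\pi(q)}^{-1}U_x(p))\in B_{Cr}$ for $q\in\Omega_r$. Applying $\lambda$ gives the result.
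\end{proof}

\subsection{Stretching the boxes}
We need the following Liouville theorem. Let $\mathcal R$ be a homogeneous, left-invariant, formally self-adjoint differential operator with real coefficients on a graded Lie group. Suppose that $\mathcal R$ is injective on the smooth vectors of every nontrivial irreducible unitary representation. Then $\mathcal R$ is hypoelliptic \cite{HN}, and every tempered distribution that it annihilates is a polynomial \cite{Gel}.

Let $\mathcal P$ be the space of polynomials on $\Gamma$ of weight at most $\ell+1$, and put
\[\mathcal E(r)=\sup_{x\in\X}\ \min_{P\in\mathcal P}\ \sup_{\Omega_r}|\Phi_x-P|.\]
Call a marking \emph{regular} at $\tau$ if $\sigma(\rho,\tau)<\ell+\eta/4$ and $\mathcal E(r)=O(r^{\ell+\eps})$ for every $\eps>0$.

\begin{lemma}\label{lem:campanato}
Let $\tau_1<\ell$ in case \textup{(I)}, and $\tau_1<\ell/2$ in case \textup{(II)}. There is $\kappa>0$ such that, if $\sigma(\rho,\tau_0)\le\ell$ and $\tau_0\le\tau\le\min((1+\kappa)\tau_0,\tau_1)$, then $\rho$ is regular at $\tau$.
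\end{lemma}
\begin{proof}
The box $\Omega_r$ for $\tau$ lies in the box $\Omega_{r^{1+\kappa}}$ for $\tau_0$. So $\sigma(\rho,\tau)<\sigma':=(1+2\kappa)\ell$, and we require $\sigma'<\ell+\eta/4$.

Suppose that $\sigma_1=\limsup\log\mathcal E(r)/\log r$ exceeds $\ell$. Fix $\eps>0$ with $\ell<\sigma_1-\eps$ and $\sigma_1+2\eps<\ell+1$. Choose $r_n\ge1$ at which $\mathcal E(r)r^{\eps-\sigma_1}\min(1,(n/r)^{3\eps})$ attains at least half of its supremum, and put $\mathcal E_n=\mathcal E(r_n)$. Then $r_n\to\infty$, $\mathcal E_nr_n^{\eps-\sigma_1}\to\infty$, and
\[\mathcal E(\Lambda r_n)\le2\max(\Lambda^\ell,\Lambda^{\ell+1})\,\mathcal E_n\qquad(\Lambda r_n\ge1).\]
Choose $x_n$ realising at least half of $\mathcal E_n$, with optimal polynomial $P_n$, and let $\phi_n=\mathcal E_n^{-1}(\Phi_{x_n}-P_n)\circ\delta_{r_n}$.

Comparing optimal polynomials at dyadic scales gives $|\phi_n|\le C\Lambda^{\ell+1}\log\Lambda$ on $\Omega_\Lambda$ for $\Lambda\ge2$. For $\Lambda\le1$ and bounded $p$, \eqref{eq:Phi} shows that $\phi_n$ lies within $2\Lambda^\ell+o(1)$ of $\mathcal P$ on $p\Omega_\Lambda$. The same comparison then bounds its oscillation on $p\Omega_\Lambda$ by $C\Lambda^c+o(1)$. So $\phi_n$ subconverges locally uniformly to a continuous function $\phi$ with the same growth bound. It does not belong to $\mathcal P$, and hence it is not a polynomial. We now derive differential equations for $\phi$, writing $r=r_n$ and $x=x_n$.

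Let $y$ be a basic letter of weight $w$. Its weight does not depend on $\tau$, and $\sigma(\rho,\tau_0)\le\ell$. So $\Phi_{xp}(e^{ty})=o(\mathcal E_n)$ for $|t|\le Cr^w$. By \eqref{eq:Phi}, $\phi$ is a polynomial of bounded degree along each integral curve of $y$. That is, $y^m\phi=0$ for some $m$.

For the other letters put $\theta=r^{-\eta/4}$ and $t=\theta r^\tau$, and let $p\in\Omega_{Cr}$. The elements $e^{\pm ty}$, and $e^{t^2y'}$ in case (II), lie in $\Omega_{\theta^{1/\tau}r}$. There $\Phi_{xp}=O(\theta^{\ell/\tau}r^{\sigma'})$. In case (I), $\hat V(e^{ty})=\hat V(1)$ for $V\in\fr k$, so \eqref{eq:Phi} gives
\[\Phi_x(pe^{ty})-\Phi_x(p)=O(\theta^{\ell/\tau}r^{\sigma'}+\theta^2r^\ell).\]
In case (II), the terms of order $t$, $t^2$ and $t^3$ in $\hat V(e^{ty})+\hat V(e^{-ty})+\hat V(e^{t^2y'})$ cancel, by the choice of $Y'$. So
\[\Phi_x(pe^{ty})+\Phi_x(pe^{-ty})+\Phi_x(pe^{t^2y'})-3\Phi_x(p)=O\big((\theta^{\ell/\tau}+\theta^4)r^{\sigma'}+\theta^2r^\ell\big).\]
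If $\kappa$ is small in terms of $\eta$, $\ell$ and $\tau_1$, these errors are $O(\theta r^\ell)$ and $O(\theta^2r^\ell)$ respectively. Divide by $\theta\mathcal E_n$, respectively by $\theta^2\mathcal E_n$, and pass to the limit in distributions. The $P_n$ contribute elements of $\mathcal P$. We find that $y\phi$, respectively $(y^2+y')\phi$, is a polynomial.

Let $A_j$ be the homogeneous operators $y^m$ and $y$, or $y^m$ and $y^2+y'$, just obtained. In a unitary representation, a smooth vector $v$ killed by all $A_j$ is killed by every letter. For $y^2+y'$ this holds because the real part of $\langle(y^2+y')v,v\rangle$ is $-\|yv\|^2$. As the weights are rational, we can choose $n_j\ge1$ so that $\mathcal R=\sum(A_j^*A_j)^{n_j}$ is homogeneous. The Liouville theorem applies to all powers of $\mathcal R$. Since $\mathcal R\phi$ is a polynomial, one of these powers annihilates $\phi$. So $\phi$ is a polynomial, a contradiction.
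\end{proof}

The polynomial part of $\Phi$ can be removed by changing the marking.

\begin{lemma}\label{lem:correct}
If some marking is regular at $\tau$, then some marking has exponent at most $\ell$ at $\tau$.
\end{lemma}
\begin{proof}
Let $\rho$ be regular, with exponent $\sigma>\ell$. We show that $\sigma$ is the weight of a monomial and that there is a regular marking of smaller exponent. Only finitely many such weights lie below $\ell+1$, so this proves the lemma.

Compare the optimal polynomials on $\Omega_r$ and $\Omega_{2r}$. The coefficient of a monomial of weight $a$ changes by $O(r^{\ell+\eps-a})$, so it converges if $a>\ell$. Thus $\Phi_x=P_x+O(r^{\ell+\eps})$ on $\Omega_r$, where the $P_x\in\mathcal P$ are uniformly bounded and only involve weights greater than $\ell$. By \eqref{eq:Phi},
\begin{equation}\label{eq:poly}
\widehat{U_x(p)}(q)=P_x(pq)-P_{xp}(q)+O(r^{\ell+\eps})\qquad(p,q\in\Omega_r).
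\end{equation}
So $\sigma$ is the largest weight occurring in some $P_x$. Let $\Psi_x$ be the part of $P_x$ of weight $\sigma$. It is the uniform limit of $r^{-\sigma}\Phi_x\circ\delta_r$, so it is continuous in $x$.

\emph{The polynomial $\Psi_x$ is independent of $x$.} Fix $p$ and let $r\to\infty$ in \eqref{eq:poly}. We see that the part of weight $\sigma$ of $\widehat{U_x(p)}$ is $\Psi_x-\Psi_{xp}$. By \eqref{eq:weight}, taking this part embeds $\fr k/\fr k^{<\sigma}$ linearly into $\mathcal P$. Apply a linear left inverse to $\Psi_x$. We obtain a continuous $b\colon\X\to\fr k/\fr k^{<\sigma}$ with $U_x(p)\equiv b(x)-b(xp)$, and this identity shows that $b$ has coordinates in $\mathcal A$. Since $\fr k$ is central modulo $\fr k^{<\sigma}$, the gauge transformation by a lift of $b$ makes $h_x$ independent of $x$ modulo $\fr k^{<\sigma}$. By (M), $\fr k=\fr k^{<\sigma}$. Hence $\Psi_x=\Psi_{xp}$, and $\Psi_x=\Psi$ is constant because $\X$ is minimal.

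\emph{The new marking.} Let $y$ be a letter of weight $w$. By \eqref{eq:poly},
\begin{equation}\label{eq:letter}
\widehat{U_x(e^{ty})}(q)=\Psi(e^{ty}q)-\Psi(q)+O(r^{\sigma-c})\qquad(|t|\le r^w,\ q\in\Omega_r).
\end{equation}
As $r\to\infty$, the spaces $\{\hat V\circ\delta_r:V\in\fr k\}$ converge to the span of the parts of top weight of the polynomials $\hat V$. By \eqref{eq:letter}, this span contains $\Psi(e^{ty}\,\cdot)-\Psi$ for every $t$. It therefore contains the derivative at $t=0$, which is homogeneous of weight $\sigma-w$. So this derivative is the part of weight $\sigma-w$ of $\hat V_y$, for some $V_y\in\fr k^{\le\sigma-w}$.

By Lemma~\ref{lem:bracket}, $r^{w+\eta+\ell-\sigma}V_y\in C\pi(\Omega_r)$ for all $r\ge1$. Hence $V_y=\pi(v_y)$, where $v_y$ is a combination of brackets of weight greater than $w$. The assignment $y\mapsto y+v_y$ defines an automorphism $\alpha$ of $\Gamma$. It preserves $\mathcal P$, it satisfies $\alpha^{\pm1}(\Omega_r)\subset\Omega_{Cr}$, and $\pi\alpha=\pi$ modulo $K$. So $\rho'=\rho\alpha^{-1}$ is a marking. Its function $U'$ satisfies
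\[\exp U_x'(\alpha(p))=\exp(-T(p))\exp U_x(p),\qquad T(p)=\log\big(\pi(p)^{-1}\pi\alpha(p)\big).\]
The polynomial map $T$ satisfies the identity \eqref{eq:U} as well. For $|t|\le r^w$, the Magnus expansion and Lemma~\ref{lem:bracket} give
\[T(e^{ty})=\int_0^t\Ad_{\pi(e^{t'y})}^{-1}V_y\,\dd t'+O(r^{\ell-\eta/2})\]
in the norm $\|\cdot\|_r$. By the choice of $V_y$, it follows that \eqref{eq:letter} holds with $T$ in place of $U_x$. Write $p\in\Omega_r$ as a bounded product of powers of letters. Then \eqref{eq:U} and Lemma~\ref{lem:bracket} show that $\|T(p)\|_r=O(r^\sigma)$, that $T$ satisfies \eqref{eq:linear}, and that $\|U_x(p)-T(p)\|_r=O(r^{\sigma-c})$. Finally, $U'_x\circ\alpha=U_x-T+O(r^\ell)$ on $\Omega_r$. So $\rho'$ has smaller exponent than $\rho$. It is regular because $\lambda(T)\in\mathcal P$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}
Start from Lemma~\ref{lem:start} and apply Lemmas~\ref{lem:campanato} and~\ref{lem:correct} finitely many times. For every allowed value of $\tau$ we obtain a marking of exponent at most $\ell$. By \eqref{eq:weight}, $\hat V$ has weight at most $\ell$ for all $V\in\fr k$. Differentiating at the identity gives
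\begin{equation}\label{eq:vanish}
\lambda([\pi(y_1),[\dots,[\pi(y_n),\fr k]]])=0\quad\text{if the letters $y_1,\dots,y_n$ have total weight}>\ell.
\end{equation}

First use case (I), with $\tau>\ell-1$. By \eqref{eq:vanish}, $\lambda([[\fr q_1,\fr y],\fr k])=0$, so $\fr y$ is an ideal. For $Y\in\fr k$, the form $\lambda([Y,[Y,\cdot]])$ therefore vanishes on $\fr y\cap\fr k$. This subspace is the kernel of the alternating form $\lambda([\cdot,\cdot])$ on $\fr k$. So the elements $Y'$ required in case (II) exist, and they can be taken homogeneous.

Now use case (II), with $2\tau>\ell-1$. Since $[\fr q,\fr k]=[\fr q_1,\fr k]$, \eqref{eq:vanish} gives $\lambda([\fr k,[\fr k,[\fr q,\fr k]]])=0$. As $\lambda$ was arbitrary, this is the first assertion. It also shows that $\lambda([X,[X',\cdot]])$ is a homomorphism on $K$ for all $X,X'\in\fr k$. Finally, for $p\in\Omega_r$,
\[|\lambda([X,[X',U_x(p)]])|\le Cr^{-2\tau}\|U_x(p)\|_r=O(r^{\ell-2\tau+\eps}).\]
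Since $\rho(\Omega_{Cr})\supset B_r$ and $\tau$ can be taken arbitrarily close to $\ell/2$, the second assertion follows.\qed

\section{Proofs of Theorems~\ref{th:A} and~\ref{th:B} and Corollary~\ref{cor:C}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:B}]
We return to the notation preceding Proposition~\ref{prop:reduction} and put $\fr l=[\fr k,\fr k]$. The Jacobi identity gives $[\fr c_2,\fr l]=0$. The proposition gives $\fr l\subset\fr c_2$ and $[\fr q,\fr l]\subset\fr c$. In particular $\fr l$ is abelian.

Let $\omega\in\fr g^*\otimes\mathcal A\otimes\fr q$ be the derivative of $h_x$ at the identity, so that $\dd\omega+\frac12[\omega,\omega]=0$. Write $\omega=\omega_0+a$ with $\omega_0=\E\omega$. Then $a$ takes values in $\fr k$, and
\begin{equation}\label{eq:MC}
\dd\omega_0+\tfrac12[\omega_0,\omega_0]=-\tfrac12\E[a,a],\qquad
\dd a+[\omega_0,a]=-\tfrac12\big([a,a]-\E[a,a]\big).
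\end{equation}
So $\omega_0$ induces a homomorphism $\varphi\colon\fr g\to\fr q/\fr l$. Through $\varphi$, the algebra $\fr g$ acts on $\fr l$ and on $\fr k/\fr c$. The obstruction to lifting $\varphi$ to $\fr q$ is the class $o\in H^2(\fr g,\fr l)$ of $-\frac12\E[a,a]$. A gauge transformation by $b\in\mathcal A\otimes\fr k$ adds $\dd b+[\omega_0,b]$ to $\omega$ modulo $\fr l$. If $\E b=0$, it therefore changes neither $\varphi$ nor $o$. We show that $o=0$.

Let $a'$ be the image of $a$ in the trivial module $\fr k/\fr c_2$. It is the derivative of an additive cocycle $\beta_x(g)$ of mean zero, which is $O((1+|g|)^{1/4})$ by Proposition~\ref{prop:reduction}. Let $\chi_j$ be the dilate by $2^j$ of a fixed smooth compactly supported probability density on $G$. Its right-invariant derivatives of positive order have $L^1$-norm $O(2^{-j})$. Put
\[b_j(x)=-\int\chi_j(g)\beta_x(g)\,\dd g,\qquad a_j=a'-\dd b_j.\]
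Then $\E b_j=0$ and $b_j=O(2^{j/4})$. By the cocycle identity, $a_j$ is the derivative at $g'=1$ of $\int\chi_j(g'^{-1}g)\beta_x(g)\,\dd g$. So $a_j$ and its derivatives are $O(2^{-3j/4})$.

Fix $J$ and apply the gauge transformation by a linear lift of $-b_J$ to $\fr k$. The new form $a$ has image $a_J$ in $\fr k/\fr c_2$. Modulo $\fr c$, the bracket of $\fr k$ factors through $\fr k/\fr c_2$ and takes values in the trivial module $(\fr l+\fr c)/\fr c$. The series
\[\Theta=\tfrac12\sum_{j\ge J}[\,b_{j+1}-b_j,\ a_j+a_{j+1}\,]\]
converges with all its derivatives to a $1$-form with values in this module. We have $\Theta=O(2^{-J/2})$ and, by telescoping, $\dd\Theta=\frac12[a_J,a_J]$. Put $\Theta_0=\Theta-\E\Theta$. By \eqref{eq:MC}, the form $a+\Theta_0$ with values in $\fr k/\fr c$ is closed, and it has mean zero.

By Lemma~\ref{lem:reduced}, $a+\Theta_0$ is a limit of exact forms $\dd t_n$, where $\dd$ now includes the action of $\fr g$. The bracket $\fr k/\fr c\times\fr k/\fr c\to\fr l$ is equivariant, so
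\[\E[a+\Theta_0,a+\Theta_0]=\lim\dd\,\E[t_n,a+\Theta_0].\]
This is a coboundary, since the complex $C^*(\fr g,\fr l)$ has finite dimension. As $[\fr c_2,\fr l]=0$, the left side equals $\E[a,a]+2\E[a_J,\Theta_0]$. Thus $o$ is represented by $\E[a_J,\Theta_0]$, which tends to zero as $J\to\infty$. Hence $o=0$.

So $\varphi$ lifts to a homomorphism $\fr g\to\fr q$. By \eqref{eq:normal} it is onto modulo $[\fr q,\fr q]$, and it is therefore onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Theorem~\ref{th:B}, with $H=Q=N$, gives a surjection $\fr g\to\fr n$. By Pansu's theorem the two Lie algebras have the same dimension, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
A finitely generated group quasiisometric to $N$ has polynomial growth. By \cite{Gro} it has a torsion-free nilpotent subgroup of finite index. This subgroup is a cocompact lattice in its real Malcev completion, which is isomorphic to $N$ by Theorem~\ref{th:A}. For the second assertion, Cornulier proved that the systolic growth of a finitely generated nilpotent group is equivalent to its word growth exactly when its Malcev completion is Carnot \cite{CorGr}. By Theorem~\ref{th:A} this condition is a quasiisometry invariant.
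\end{proof}

\end{document}
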